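\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega_\mu}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\ov}{\overline}
\newcommand{\M}{\mathcal{M}}

\title{Sharp H\"ormander--Sogge bounds for eigenfunctions\\ of the $p$-Laplacian with two parameters\footnote{AMS Subject Classifications: 35P30, 35J92, 35B45, 42B37}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the Lebesgue norms of eigenfunctions of the Dirichlet $p$-Laplacian can grow with the eigenvalue $\lambda=\mu^p$. In every bounded Lipschitz domain of $\R^N$, every eigenfunction satisfies $\|u\|_r\le C\mu^{(N-1)/p-N/r}\|u\|_p$. This holds for $r=\infty$ and all $p>1$, and for $r\ge p\max\{2,\frac{N+2}{N-1}\}$ when $p\ge2$. These are nonlinear versions of the theorems of H\"ormander, Sogge and Smith--Sogge. The exponent is optimal, and for $p\geq2$ and $N=2,3,4$ we obtain the optimal exponent for every $r\ge p$. The bounds extend to the two-parameter Fu\v{c}\'ik problem, but fail for the $(p,q)$-Laplacian.

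\smallskip\noindent
{\bf keywords}: $p$-Laplacian, Fu\v{c}\'ik spectrum, $(p,q)$-Laplacian, eigenfunction bounds, stress tensor, interaction Morawetz inequality
\end{abstract}

\section{Introduction}

This article deals with the size of solutions of
\[
\left\{
\begin{aligned}
-&\Delta_p u=\alpha u_+^{p-1}-\beta u_-^{p-1} &&\text{in }\Omega,\\
&u=0 &&\text{on }\partial\Omega,
\end{aligned}\right.
\leqno{(F;\alpha,\beta)}
\]
when $\alpha,\beta>0$ are large. Here $\Omega\subset\R^N$, $N\ge2$, is a bounded Lipschitz domain, $1<p<\infty$, $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$ and $u_\pm=\max\{\pm u,0\}$. Solutions are weak solutions in $W_0^{1,p}(\Omega)$, and $\|\cdot\|_r$ is the $L^r$ norm. The case $\alpha=\beta$ is the eigenvalue problem for the $p$-Laplacian, and the general case is the Fu\v{c}\'ik problem \cite{CFG}. We call $\mu:=\alpha^{1/p}$ the \emph{frequency}.

Taking $(F;\alpha,\beta)$ as a model, Bobkov and Tanaka \cite{BT} described the parameters for which
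\begin{equation}\label{pq}
-\Delta_pu-\Delta_qu=\alpha|u|^{p-2}u+\beta|u|^{q-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
has a positive solution. Their analysis rests on the \emph{first} eigenfunctions of $-\Delta_p$ and $-\Delta_q$. Going further into the spectrum leads to a basic question of the subject: how much of the linear theory of \emph{higher} eigenfunctions survives without linearity? Some of it does not. For instance, there can be eigenvalues outside the Ljusternik--Schnirelmann sequence \cite{nonLS}.

We consider the growth of eigenfunctions. To our knowledge, the best available estimate is
\begin{equation}\label{moser}
\|u\|_r\le C\mu^{\frac Np-\frac Nr}\|u\|_p,\qquad p\le r\le\infty,
\end{equation}
which comes from Moser iteration or symmetrization \cite{AFT,Li}. It allows $u$ to concentrate in a single ball of radius $1/\mu$. For the Laplacian such concentration is impossible, as H\"ormander \cite{Ho} ($r=\infty$) and Sogge \cite{So} showed on closed manifolds. For domains one has the following result.

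\begin{theorem}[Grieser \cite{Gr}; Smith and Sogge \cite{SS}]\label{thm:SS}
Let $\partial\Omega$ be smooth, and let $-\Delta u=\mu^2u$ in $\Omega$ and $u=0$ on $\partial\Omega$. Then $\|u\|_r\le C\mu^{\frac{N-1}2-\frac Nr}\|u\|_2$, provided $r\ge8$ if $N=2$, $r\ge5$ if $N=3$, and $r\ge4$ if $N\ge4$.
\end{theorem}

See \cite{bdry} for recent progress in the smooth linear case, \cite{KST} for Lipschitz coefficients, and \cite{CT} for non-concentration in small balls. The proofs of Theorem~\ref{thm:SS} use the wave equation and superposition, and neither is available for $(F;\alpha,\beta)$. We show that the theorem nevertheless holds for the nonlinear problem, with $|u|^p$ in the role of $|u|^2$.

Our proof uses conservation of momentum, and it borrows several ideas. Section~\ref{sec:sup} adapts the multipliers of Rellich and Morawetz in the manner of Perthame and Vega \cite{PeV}. Section~\ref{sec:bil} is a stationary, rotation-invariant form of the interaction Morawetz inequalities for Schr\"odinger equations \cite{CKSTT,PlV}, and is also related to Serre's work on divergence-free positive tensors \cite{Se}.

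Those inequalities depend on an algebraic fact: the pressure term is the Laplacian of a density, and therefore has a good sign. This fact is false for $(F;\alpha,\beta)$, and the main new step is to recover it after averaging. Where $u$ is close to a plane wave, we use a quantitative version of Whitham's averaging over the phase \cite{Wh}. Where it is not, the bilinear inequality is coercive and absorbs the error.

\section{Main results}

Fix $K\ge1$ and assume throughout that $K^{-1}\le\beta/\alpha\le K$. Constants depend only on $\Omega$, $N$, $p$ and $K$ unless stated otherwise. The first result is H\"ormander's bound, for all $p$.

\begin{theorem}\label{thm:sup}
Let $1<p<\infty$. Every solution of $(F;\alpha,\beta)$ satisfies
\[
\int_{\Omega\cap B(x,\rho)}|u|^p\le C\rho\,\|u\|_p^p\quad(x\in\R^N,\ \rho\ge1/\mu),
\qquad\quad \|u\|_\infty\le C\mu^{\frac{N-1}p}\|u\|_p .
\]
\end{theorem}

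Our main result concerns finite exponents. Put
\[
r_*:=p\,\max\Big\{2,\frac{N+2}{N-1}\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $p\ge2$. Every solution of $(F;\alpha,\beta)$ satisfies
\begin{equation}\label{large}
\|u\|_r\le C\mu^{\frac{N-1}p-\frac Nr}\|u\|_p\qquad\text{for } r_*\le r\le\infty .
\end{equation}
If $N\in\{2,3,4\}$, then also
\begin{equation}\label{small}
\|u\|_r\le C\mu^{\frac{2(N-1)}3\left(\frac1p-\frac1r\right)}\|u\|_p\qquad\text{for } p\le r\le r_* .
\end{equation}
\end{theorem}

Thus \eqref{large} improves \eqref{moser} by the factor $\mu^{-1/p}$, with no loss at the endpoint $r_*$. For $p=2$ its range is exactly that of Theorem~\ref{thm:SS}. No variational characterization of $u$ is assumed, and no unique continuation property is used. Our claim of novelty concerns the nonlinear cases, namely $p\neq2$, and $p=2$ with $\alpha\ne\beta$.

None of these exponents can be lowered.

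\begin{proposition}\label{prop:sharp}
Let $\alpha=\beta$. In each of the following cases there are eigenfunctions with $\mu\to\infty$ such that, for all $p\le r\le\infty$,
\begin{itemize}
\item[\rm(i)] $\|u\|_r\ge c\mu^{\frac{N-1}p-\frac Nr}\|u\|_p$, if $p>1$ and $\Omega$ is a ball;
\item[\rm(ii)] $\|u\|_r\ge c\mu^{\frac{2(N-1)}3(\frac1p-\frac1r)}\|u\|_p$, if $p\ge2$ and $\Omega$ is the convex domain $\{(x',x'')\in\R^2\times\R^{N-2}:|x'|+|x''|<1\}$, which is a disc for $N=2$.
\end{itemize}
\end{proposition}

For $p\ge2$ and $N\le4$, the optimal growth in Lipschitz domains is therefore known for every $r\geq p$. We do not determine it for $1<p<2$ and $p<r<\infty$, or for $N\ge5$ and $p<r<2p$.

Homogeneity is essential. For \eqref{pq}, even the positive solutions found in \cite{BT} can saturate \eqref{moser}.

\begin{proposition}\label{prop:pq}
Let $1<q<p$ and $\partial\Omega\in C^2$. For all large $\mu$, problem \eqref{pq} with $(\alpha,\beta)=(\mu^p,-\mu^q)$ has a positive solution with $\|u\|_\infty\ge c\mu^{N/p}\|u\|_p$, where $c>0$ is independent of $\mu$.
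\end{proposition}

Section~\ref{sec:sup} contains the proof of Theorem~\ref{thm:sup}. Section~\ref{sec:av} develops the averaging estimate and Section~\ref{sec:bil} the bilinear inequality. They are combined in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. Proposition~\ref{prop:sharp} is proved in Section~\ref{sec:sharp}. Appendix~\ref{app:A} supplies a second-order estimate, and Appendix~\ref{app:B} proves Proposition~\ref{prop:pq}.

\section{Proof of Theorem \ref{thm:sup}}\label{sec:sup}

Let $u\neq0$ be a solution. Poincar\'e's inequality gives $\mu\ge c>0$. Until the end of Section~\ref{sec:main} we replace $u$ by $u(\cdot/\mu)$, extended by zero. Then
\[
-\Delta_pu=f(u)\quad\text{in }\Om:=\mu\Omega,\qquad f(t):=t_+^{p-1}-\tfrac\beta\alpha\, t_-^{p-1}.
\]
We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $p'=p/(p-1)$. Put $U(t):=tf(t)$, so that $U'=pf$ and $U(t)$ is comparable to $|t|^p$. Define
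\begin{gather*}
w:=|\nabla u|,\qquad V:=w^{p-2}\nabla u,\qquad J:=uV,\qquad T:=V\otimes\nabla u,\\
s:=w^p-U(u),\qquad P:=(p-1)w^p+U(u)=pw^p-s,\qquad S:=T-\frac sp\,I,
\end{gather*}
and
\[
F:=\mu^{-1}\int P .
\]
The tensor $T$ is symmetric and non-negative, $\tr T=w^p$, and $|J|+|S|\lesssim P$. Testing the equation with multiples of $u$ gives
\begin{equation}\label{divJ}
\dv J=s\quad\text{in }\mathcal D'(\R^N).
\end{equation}
In particular $\int P=p\int U(u)$. Hence $F$ is comparable to $\mu^{N-1}\|u\|_p^p$, where the norm is that of the \emph{original} solution.

By \eqref{divJ} and Young's inequality, there is $\varepsilon_0>0$ such that, for non-negative Lipschitz functions $\eta$ and $\zeta$,
\begin{align}
\int\eta P&\lesssim\int\eta w^p\qquad\text{if }|\nabla\eta|\le\varepsilon_0\eta,\label{equi}\\
\int\zeta^pP&\lesssim\int(\zeta^p+|\nabla\zeta|^p)|u|^p.\label{cacc}
\end{align}
Since $-\Delta_pu_\pm\le Cu_\pm^{p-1}$ in $\R^N$, the local bound for subsolutions \cite{Tr} gives
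\begin{equation}\label{loc}
|u(x)|^p\lesssim\int_{B(x,2)}P .
\end{equation}

\begin{lemma}\label{lem:m}
There is a vector measure $m$ with $|m|(\R^N)\lesssim F$ such that
\begin{equation}\label{divS}
\int S:\nabla X=\int X\cdot dm\qquad\text{for all }X\in C^1(\R^N;\R^N).
\end{equation}
\end{lemma}

\begin{proof}
A bounded Lipschitz domain admits a smooth vector field that points inward and is uniformly transversal to the boundary \cite[Lemma 1.5.1.9]{Gv}. After rescaling, we obtain a field $X_0$ with $|\nabla X_0|\lesssim\mu^{-1}$ and a number $\varepsilon>0$, independent of $\mu$, with the following property. If $Y\in C^1_c$ and $|Y-X_0|\le\varepsilon$, then $\mathrm{id}+tY$ maps $\ov\Om$ into $\Om$ for small $t>0$.

For such $Y$, the function $u\circ(\mathrm{id}+tY)^{-1}$ belongs to $W_0^{1,p}(\Om)$. On this space $u$ minimizes the convex functional $v\mapsto\int(\frac1p|\nabla v|^p-f(u)v)$. The right derivative of the functional at $t=0$ equals $-\int S:\nabla Y$, so $\int S:\nabla Y\le0$.

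Taking $Y=X_0\pm\varepsilon X$ with $|X|\le1$, we get $|\int S:\nabla X|\le\varepsilon^{-1}|\int S:\nabla X_0|\lesssim F$. The Riesz representation theorem completes the proof.
\end{proof}

Given $x\in\R^N$ and $R\ge1$, write $z=y-x$, $\omega=z/|z|$ and $\jz=(R^2+|z|^2)^{1/2}$. For a symmetric matrix $A$, put $A_{\rm ang}:=\tr A-A\omega\cdot\omega$.

\begin{lemma}\label{lem:mor}
For all $x\in\R^N$ and $R\ge1$,
\[
\frac1R\int_{B(x,R)}P\,dy+R\int\frac{P}{\jz^2}\,dy+\int\frac{T_{\rm ang}}{\jz}\,dy\lesssim F .
\]
\end{lemma}

\begin{proof}
We have $D^2\jz=R^2\jz^{-3}\omega\otimes\omega+\jz^{-1}(I-\omega\otimes\omega)$ and $|\nabla\Delta\jz|\lesssim\jz^{-2}$. Apply \eqref{divS} to $X=\nabla\jz$ and use \eqref{divJ}:
\[
\int\Big(\frac{R^2w^p}{\jz^3}+\frac{T_{\rm ang}}{\jz}\Big)\lesssim\int T:D^2\jz=\int X\cdot dm-\frac1p\int J\cdot\nabla\Delta\jz\lesssim F+\int\frac P{\jz^2}.
\]
Let $R_0\ge1+3/\varepsilon_0$ and $L:=\sup_{R\ge R_0}R^{-1}\int_{B(x,R)}P<\infty$. For $R\ge R_0$, a dyadic decomposition bounds the last integral by $CL/R$. By \eqref{equi}, the left-hand side controls $R^{-1}\int_{B(x,R)}P$. Therefore $L\le CF+CL/R_0$.

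Fixing $R_0$ large gives $L\lesssim F$, and the lemma follows for $R\ge R_0$. The case $1\le R\le R_0$ follows from the case $R=R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sup}]
Lemma~\ref{lem:mor} and \eqref{loc} give $\int_{B(x,R)}|u|^p\lesssim FR$ for $R\geq1$, and $|u|^p\lesssim F$. Scaling back gives both assertions.
\end{proof}

\section{Averaging over the phase}\label{sec:av}

In this section $p\ge2$ and $\mu$ is large. We show that, after averaging, $J$ is a \emph{positive} multiple of $\nabla P$ up to a controlled error.

\subsection*{Distance from a plane wave}

Fix an orthonormal basis $e_1,\dots,e_N$. All constants are independent of this choice. Write $x=(x_1,x')$, $V=(V_1,V')$, $Z:=\nabla'u$, and
\[
T^\perp:=\tr T-T_{11}=w^{p-2}|Z|^2,\qquad \mathcal D:=P^{1-2/p}|Z|^2+w^{p-2}|\nabla Z|^2 .
\]
The regularity needed below is recorded in Appendix~\ref{app:A}. We set $\mathcal D=0$ where $w=0$. With $d:=\operatorname{dist}(\cdot,\partial\Om)$, define $\delta\ge0$ in $\Om\cap\{P>0\}$ by
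\[
P\delta^2=\mathcal D\,\mathbf 1_{\{d>1\}}+P\,\mathbf 1_{\{d<2\}},
\]
and put $\delta=0$ elsewhere. Note that
\begin{equation}\label{Tdelta}
T^\perp\lesssim P\min\{\delta,\delta^2\},\qquad |T_{1j}|\lesssim(PT^\perp)^{1/2}\lesssim P\delta\quad(j\ge2),\qquad S_{11}=\frac Pp-T^\perp .
\end{equation}

\begin{lemma}\label{lem:delta}
If $\eta>0$ is Lipschitz and $|\nabla\eta|\le\eta$, then
\[
\int\eta P\delta^2\lesssim\int\eta T^\perp+\int\eta\,d|m|.
\]
\end{lemma}

\begin{proof}
The term containing $\mathcal D$ is bounded by Lemma~\ref{lem:second}, applied with $\zeta=\eta^{1/2}\min\{1,(2d-1)_+\}$ in $\Om$. By a covering argument, it remains to show that for $x_0\in\partial\Om$ and a fixed constant $L_0$,
\begin{equation}\label{layer}
\int_{B(x_0,3)}P\lesssim\int_{B(x_0,L_0)}T^\perp+|m|(B(x_0,L_0)).
\end{equation}

Since $\Omega$ is Lipschitz and $\mu$ is large, we may translate so that $u=0$ in $B(0,2)$ and $|x_0|\le C$. Choose a constant $L\geq1$ such that $h:=(L-|x_1|-|x'|^2)_+\ge1$ in $B(x_0,3)$. Let
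\[
\Sigma:=\{|x_1|<1,\ |x'|<2L\},\qquad\Sigma':=\{|x_1|<\tfrac12,\ |x'|<L\}.
\]
By \eqref{cacc}, Poincar\'e's inequality in the variables $x'$, and $p\ge2$,
\[
\int_{\Sigma'}P\lesssim\int_\Sigma|u|^p\lesssim\int_\Sigma|Z|^p\le\int_\Sigma T^\perp .
\]

Now apply \eqref{divS} to $X=\kappa(x_1)h^3e_1$, where $\kappa$ is smooth, vanishes near $0$, and equals $\operatorname{sign}x_1$ for $|x_1|\ge\frac12$. In the latter region $\partial_1X_1=-3h^2$ and $|\nabla'X_1|\lesssim h^2$. So \eqref{Tdelta} gives
\[
\int h^2P\lesssim\int_{\Sigma'}P+\int h^2\big(T^\perp+(PT^\perp)^{1/2}\big)+|m|(\operatorname{supp}h).
\]
Young's inequality yields \eqref{layer}.
\end{proof}

\subsection*{Amplitude and phase}

Let $(a,b)$ be the periodic solution of
\[
a'=|b|^{p'-2}b,\qquad b'=-f(a),\qquad (p-1)|b|^{p'}+U(a)=1,\qquad (a,b)(0)=(1,0).
\]
The function $a$ is even, $b$ is odd, and their period $\ell$ is bounded above and below in terms of $p$ and $K$. Put $v:=V_1$ and $v^*:=|v|^{p'-2}v$. Define $H$, and $\varphi\in\R/\ell\mathbb Z$ where $H>0$, by
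\[
H:=(p-1)|v|^{p'}+U(u),\qquad u=H^{1/p}a(\varphi),\qquad v=H^{1/p'}b(\varphi).
\]
These are $C^1$ functions of $(u,v)\neq(0,0)$, and
\begin{equation}\label{forms}
dH=p\big(f(u)\,du+v^*dv\big),\qquad H\,d\varphi=(p-1)v\,du-u\,dv .
\end{equation}

Since $p\ge2$, the number $v^*$ has the sign of $\partial_1u$, and
\begin{equation}\label{compare}
|\partial_1u|\le|v^*|\le w\le|\partial_1u|+|Z|,\qquad 0\le P-H\le(p-1)T^\perp .
\end{equation}
In $\Om\cap\{d>1\}$ we have $Z=O(P^{1/p}\delta)$ and $\nabla'V=O(P^{1/p'}\delta)$. Hence, by \eqref{compare} and the equation,
\[
\partial_1u=v^*+O(P^{1/p}\delta),\qquad\partial_1v=-f(u)+O(P^{1/p'}\delta).
\]
Together with \eqref{forms}, this gives
\begin{equation}\label{grad}
|\nabla H|+|\nabla P|\lesssim P\delta,\qquad H|\nabla\varphi-e_1|\lesssim P\delta\qquad\text{a.e.\ in }\Om\cap\{d>1\},
\end{equation}
the second bound being understood where $H>0$. For $P$ we have used the formula $\partial_iP=p(\nabla u\cdot\partial_iV+f(u)\partial_iu)$. For $i=1$ it reads $\partial_1P=p(Z\cdot\partial_1V'-\partial_1u\,\dv'V')$, and we apply \eqref{DV} and $|Z|\le w$.

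Choose a smooth $\Theta:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Put
\[
\vartheta:=\Theta(H/P)\min\{1,(d-1)_+\}\quad\text{in }\Om\cap\{P>0\},
\]
and $\vartheta=0$ elsewhere. By \eqref{Tdelta} and \eqref{compare}, $\delta\ge c>0$ wherever $P>0$ and $\vartheta<1$. Consequently, on $\{P>0\}$,
\begin{equation}\label{cut}
1-\vartheta+|\nabla\vartheta|\lesssim\delta,\qquad 1-\vartheta+|\nabla\vartheta|\lesssim\delta^2,\qquad P-\vartheta H\lesssim P\delta .
\end{equation}

Let $\Psi\in C^1(\R/\ell\mathbb Z)$. By homogeneity, $\Theta(H/P)H\Psi(\varphi)$ is a $C^1$ function of $(u,V)$, including at the origin. So $\vartheta H\Psi(\varphi)\in W^{1,2}(\R^N)$, and
\begin{equation}\label{transport}
\nabla\big(\vartheta H\Psi(\varphi)\big)=\vartheta H\Psi'(\varphi)e_1+O(\|\Psi\|_{C^1}P\delta).
\end{equation}

Finally, define
\[
\Phi_0:=\frac1p\,a^2|a'|^{p-2},\qquad c_0:=\frac1\ell\int_0^\ell\Phi_0>0 .
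\]
Set $\gamma:=p-2$ if $2<p<3$, and $\gamma:=1$ otherwise.

\subsection*{The averaged identities}

For a kernel $\zeta$, write $\zeta_\tau=\tau^{-N}\zeta(\cdot/\tau)$. We call $\zeta$ \emph{admissible} if it is a Schwartz function and $\widehat\zeta$ is supported in $\ov{B(0,2)}$. Let $\eta(x):=(1+|x|)^{-N-2}$, and let a bar denote convolution with $\eta_\tau$.

\begin{lemma}\label{lem:av}
There is $\tau_0\ge1$ such that, for admissible $\zeta$, $\tau\ge\tau_0$ and $j\ge2$,
\begin{align}
|\zeta_\tau*\nabla P|+|\zeta_\tau*J_1|&\lesssim\ov{P\delta},\label{av1}\\
|\zeta_\tau*\partial_1P|&\lesssim\tau^{-1}\ov{P\delta}+\ov{|m|},\label{av2}\\
|\zeta_\tau*(J_j-c_0\partial_jP)|&\lesssim\tau^{-1}\ov{P\delta}+\ov{P\delta^{1+\gamma}}+\ov{P\delta^2}.\label{av3}
\end{align}
The implied constants may depend on $\zeta$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We claim that every continuous periodic $\Psi$ with mean zero satisfies
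\begin{equation}\label{osc}
|\zeta_\tau*(\vartheta H\Psi(\varphi))|\lesssim\|\Psi\|_\infty\,\ov{P\delta}.
\end{equation}
Choose a Schwartz function $\sigma$ with $\widehat\sigma=1$ on $B(0,2)$. Then $\partial_1^i\zeta=\zeta*(\partial_1\sigma)^{*i}$. Since the weight $1/\eta$ is submultiplicative, it follows that
\[
|\partial_1^i\zeta_\tau|\le C_\zeta(C/\tau)^i\eta_\tau\qquad\text{for all }i\ge0.
\]

Let $\Psi_0=\Psi$, and let $\Psi_{i+1}$ be the mean-zero primitive of $\Psi_i$. Then $\|\Psi_i\|_\infty\le\ell^i\|\Psi\|_\infty$. By \eqref{transport},
\[
\vartheta H\Psi_i(\varphi)=\partial_1\big(\vartheta H\Psi_{i+1}(\varphi)\big)+O(C^i\|\Psi\|_\infty P\delta).
\]
We iterate this identity, moving the derivatives onto $\zeta_\tau$. After $n$ steps, the left-hand side of \eqref{osc} is bounded by a constant times
\[
\|\Psi\|_\infty\Big((C/\tau)^n\,\ov P+\sum_{i<n}(C/\tau)^i\,\ov{P\delta}\Big).
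\]
For $\tau\ge2C$, letting $n\to\infty$ proves the claim.

{\bf Step 2.} We have $P=\vartheta H+O(P\delta)$ and $\nabla(\vartheta H)=O(P\delta)$. Also $J_1=\vartheta H\,(ab)(\varphi)+O(P\delta)$, and $ab$ is odd. Together with \eqref{osc}, these facts give \eqref{av1}. The first component of \eqref{divS} is
\[
\partial_1\Big(\frac Pp-T^\perp\Big)+\sum_{j\ge2}\partial_jT_{1j}=-m_1,
\]
so \eqref{av2} follows from \eqref{Tdelta}.

{\bf Step 3.} Let $\Phi_1$ be the mean-zero primitive of $ab$, and let $\Phi_2$ be a primitive of $\Phi_0-\Phi_1-c_0$. Both are periodic and of class $C^1$. We omit their argument $\varphi$. Below, $\mathcal R$ denotes any term that is $O(P\delta^{1+\gamma}+P\delta^2)$.

By \eqref{compare} and \eqref{cut},
\[
J_j=uw^{p-2}\partial_ju=\vartheta\,u|v^*|^{p-2}\partial_ju+\mathcal R.
\]
Differentiating $u=H^{1/p}a(\varphi)$ and using $v^*=H^{1/p}a'(\varphi)$, we find
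\[
u|v^*|^{p-2}\partial_ju=\Phi_0\,\partial_jH+H\Phi_1'\,\partial_j\varphi .
\]
Hence, by \eqref{cut},
\begin{equation}\label{Jj}
J_j=c_0\,\partial_j(\vartheta H)+\partial_j(\vartheta H\Phi_1)+\vartheta\Phi_2'\,\partial_jH+\mathcal R .
\end{equation}

The third term oscillates. To exploit this, put $Q:=\vartheta\Phi_2$. Then $\nabla Q=\vartheta\Phi_2'e_1+O(\delta)$ on $\{P>0\}$, and \eqref{grad} gives
\[
\vartheta\Phi_2'\,\partial_jH=\partial_1Q\,\partial_jH-\partial_jQ\,\partial_1H+\mathcal R
=\partial_1(Q\,\partial_jH)-\partial_j(Q\,\partial_1H)+\mathcal R .
\]
To justify the last equality in $\mathcal D'(\R^N)$, first replace $Q$ by $\Theta(P/\varepsilon)Q$. This function lies in $W^{1,2}$ and has compact support in $\Om$, so the Jacobian identity holds for it. The extra terms are $O(P\delta^2\mathbf 1_{\{0<P<\varepsilon\}})$ by \eqref{grad}, and they tend to zero in $L^1$.

Since $Q\nabla H$ and $P-\vartheta H$ are $O(P\delta)$, identity \eqref{Jj} becomes
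\[
J_j-c_0\partial_jP=\partial_j(\vartheta H\Phi_1)+\dv\big(O(P\delta)\big)+\mathcal R .
\]
Convolve with $\zeta_\tau$ and apply \eqref{osc} to the admissible kernel $\partial_j\zeta$. This proves \eqref{av3}.
\end{proof}

We now remove the dependence on the basis. Define
\begin{gather*}
W(x,y):=\tr T(x)\tr T(y)-T(x):T(y)\ge0,\\
\M(\tau):=\sup_{R\ge\tau}R^{-2}\iint_{|x-y|\le R}W\,dx\,dy .
\end{gather*}
The function $\M$ is non-increasing, and it is finite because $T\in L^1$. We enlarge $\tau_0$ so that \eqref{equi} and Lemma~\ref{lem:delta} apply to $\eta_\tau$ for $\tau\ge\tau_0$.

\begin{proposition}\label{prop:err}
For admissible $\psi,k$ and $\tau\ge\tau_0$,
\[
\tau^N\int\big|\psi_\tau*(J-c_0\nabla P)\cdot\nabla\Delta(k_\tau*P)\big|\,dx\lesssim\tau^{-\gamma}\M(\tau)+\tau^{-1}F^2 .
\]
\end{proposition}

\begin{proof}
Denote the integrand by $\mathcal E(x)$ and fix $x$. Choose $e_1$ to be an eigenvector of $\ov T(x)$ for its largest eigenvalue, and put $\theta^2:=\ov{P\delta^2}/\ov P$ at $x$. We claim that
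\begin{equation}\label{Ept}
\mathcal E\lesssim\tau^{-2-\gamma}\theta^2\,\ov P^{\,2}+\tau^{-2}\,\ov P\,\ov{|m|}.
\end{equation}
The two factors in $\mathcal E$ are always $O(\ov P)$ and $O(\tau^{-3}\ov P)$. This proves \eqref{Ept} if $\theta\ge1$.

Let $\theta\le1$. H\"older's inequality gives $\ov{P\delta^t}\le\theta^t\ov P$ for $1\le t\le2$. By \eqref{av1} and \eqref{av3}, the components $j\ge2$ contribute at most a constant times
\[
(\tau^{-1}\theta+\theta^{1+\gamma})\,\ov P\cdot\tau^{-2}\min\{\theta,\tau^{-1}\}\,\ov P\lesssim\tau^{-2-\gamma}\theta^2\,\ov P^{\,2}.
\]
By \eqref{av1} and \eqref{av2}, the first component contributes at most a constant times $\theta\ov P\cdot\tau^{-2}(\tau^{-1}\theta\ov P+\ov{|m|})$. So \eqref{Ept} holds.

By \eqref{equi}, Lemma~\ref{lem:delta} and the choice of $e_1$,
\[
\theta^2\,\ov P^{\,2}\lesssim\tr\ov T\cdot\ov{T^\perp}+\ov P\,\ov{|m|}\lesssim(\tr\ov T)^2-|\ov T|^2+\ov P\,\ov{|m|}.
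\]
The last expression does not depend on the basis, so we may integrate in $x$. Since $\eta*\eta\lesssim\eta$, a dyadic decomposition gives
\[
\tau^{N-2}\int\big((\tr\ov T)^2-|\ov T|^2\big)=\tau^{N-2}\iint(\eta_\tau*\eta_\tau)(x-y)\,W\,dx\,dy\lesssim\M(\tau).
\]
Finally, $\ov P\lesssim F\tau^{1-N}$ by Lemma~\ref{lem:mor}, and $\int\ov{|m|}\lesssim F$ by Lemma~\ref{lem:m}. Thus $\tau^{N-2}\int\ov P\,\ov{|m|}\lesssim\tau^{-1}F^2$.
\end{proof}

\section{A bilinear inequality}\label{sec:bil}

Take a non-zero, non-negative, radially non-increasing function in $C_c^\infty(B(0,\frac12))$, and let $\chi$ be the square of its inverse Fourier transform. Then $\chi\ge0$ is radial and $\chi(0)>0$. Moreover, $\widehat\chi$ is radially non-increasing and supported in $B(0,1)$. We identify radial functions with their profiles, and put
\[
\psi(z):=\int_{|z|}^\infty t\chi(t)\,dt .
\]
From $\nabla\psi=-z\chi$ we get $\xi\widehat\psi=-\nabla\widehat\chi$. Therefore $\psi$ is admissible, $\widehat\psi\ge0$, $\widehat\psi(0)>0$, and $\widehat\psi$ is supported in $B(0,1)$.

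For $R\ge1$ define the smooth function
\begin{equation}\label{G}
G(z):=\int_R^\infty\big(\psi(0)-\psi(z/\tau)\big)\frac{d\tau}\tau .
\end{equation}
With $g(t):=\psi(0)-\psi(t)$ we have
\[
\nabla G=g(|z|/R)\frac{\omega}{|z|},\qquad|\nabla G|\lesssim\jz^{-1},\qquad|D^2G|\lesssim\jz^{-2}.
\]

\begin{proposition}\label{prop:bil}
There is $c\in(0,1)$ such that, for all $R\ge1$,
\[
\frac c{R^2}\iint_{|x-y|\le cR}W-\frac1{p^2}\iint\Delta G(x-y)\,s(x)P(y)\le CF^2 .
\]
\end{proposition}

\begin{proof}
For a symmetric tensor field $A$, put $A^\sharp:=(\tr A)I-A$ and
\[
\mathcal B(A):=\iint\tr\big(D^2G(x-y)\,A(x)A^\sharp(y)\big)\,dx\,dy .
\]
By \eqref{divJ} and Lemma~\ref{lem:mor}, for every $x$,
\begin{equation}\label{sG}
\Big|\int s(y)\nabla G(y-x)\,dy\Big|\lesssim\int\frac P{\jz^2}\lesssim F .
\end{equation}

{\bf Step 1: lower bound for $\mathcal B(T)$.} Write $T(x)=n\otimes n$ and $T(y)=\tilde n\otimes\tilde n$. Use an orthonormal eigenbasis of $D^2G(x-y)$, with eigenvalues $d_i$. After symmetrization in $x$ and $y$, the integrand of $\mathcal B(T)$ is
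\[
\frac12\sum_{i<j}(d_i+d_j)(n_i\tilde n_j-n_j\tilde n_i)^2,
\qquad\text{while}\qquad W=\sum_{i<j}(n_i\tilde n_j-n_j\tilde n_i)^2 .
\]
With $z=y-x$, each sum $d_i+d_j$ equals either $2g(|z|/R)/|z|^2$ or $R^{-2}\chi(z/R)$. Both are non-negative, and both are at least $2cR^{-2}$ for $|z|\le cR$ if $c$ is small. Hence
\[
\mathcal B(T)\ge cR^{-2}\iint_{|x-y|\le cR}W .
\]

{\bf Step 2: $|\mathcal B(S)|\lesssim F^2$.} Applying \eqref{divS} in the variable $x$, we get
\[
\mathcal B(S)=-\int\Big(\int S^\sharp(y)\nabla G(y-x)\,dy\Big)\cdot dm(x).
\]
It suffices to bound the inner integral by $CF$.

Fix $x$ and a unit vector $e$. The field $X(y):=g(|z|/R)(\omega\cdot e)\omega$ is bounded, and it is $C^1$ because $g(t)=O(t^2)$. Direct differentiation gives
\[
e\cdot S^\sharp\nabla G=2(e\cdot\nabla G)\,S_{\rm ang}+R^{-1}g'(|z|/R)(\omega\cdot e)\,S\omega\cdot\omega-S:\nabla X .
\]
Each of the three terms has integral $O(F)$:
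\begin{itemize}
\item for the first, write $S_{\rm ang}=T_{\rm ang}-(N-1)s/p$ and use Lemma~\ref{lem:mor} and \eqref{sG};
\item for the second, use $R^{-1}g'(|z|/R)\lesssim R\jz^{-2}$ and Lemma~\ref{lem:mor};
\item for the third, use Lemma~\ref{lem:m}.
\end{itemize}

{\bf Step 3.} Substitute $S=T-\frac spI$ and $S^\sharp=T^\sharp-(N-1)\frac spI$. Since $T^\sharp=\frac PpI-S$ and $G$ is even, we obtain
\[
\mathcal B(S)=\mathcal B(T)-\frac1{p^2}\iint\Delta G(x-y)\,s(x)P(y)-\frac{N-2}p\iint s(x)\,D^2G(x-y):S(y).
\]
The last integral is $O(F^2)$, by \eqref{divS} in the variable $y$ and then \eqref{sG}. Steps 1 and 2 finish the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For bounded $\mu$ the theorem follows from Theorem~\ref{thm:sup}, so assume that $\mu$ is large. Fix a radial admissible $k$ with $\widehat k=1$ on $B(0,1)$.

{\bf Step 1: a Sobolev bound for $P$.} Let $R\ge\tau_0$. By \eqref{G}, \eqref{divJ} and $\psi=\psi*k$,
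\[
-\iint\Delta G(x-y)\,s(x)P(y)=-\int_R^\infty\tau^N\int(\psi_\tau*J)\cdot\nabla\Delta(k_\tau*P)\,dx\,\frac{d\tau}\tau .
\]
Replace $J$ by $c_0\nabla P$ on the right. By Proposition~\ref{prop:err}, the error is $O(R^{-\gamma}\M(R)+F^2)$. By Plancherel's theorem, the new expression equals
\[
\frac{c_0}{(2\pi)^N}\int|\xi|^4|\widehat P|^2\int_R^\infty\tau^N\widehat\psi(\tau\xi)\frac{d\tau}\tau\,d\xi
\ \ge\ c\int_{|\xi|\le c/R}|\xi|^{4-N}|\widehat P|^2\,d\xi .
\]
Here we used $c_0>0$, $\widehat\psi\ge0$ and $\widehat\psi(0)>0$. Proposition~\ref{prop:bil} now gives, with some $c\in(0,1)$,
\begin{equation}\label{key}
R^{-2}\iint_{|x-y|\le cR}W+\int_{|\xi|\le c/R}|\xi|^{4-N}|\widehat P|^2\,d\xi\lesssim F^2+R^{-\gamma}\M(R).
\end{equation}

Let $R_1\ge\tau_0$. Taking the supremum over $R\ge R_1/c$ in \eqref{key} yields
\[
\M(R_1)\le CF^2+CR_1^{-\gamma}\M(R_1),
\]
with $C$ independent of $R_1$. Since $\M(R_1)<\infty$, we may fix a large constant $R_1$ and conclude that $\M(R_1)\lesssim F^2$.

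Choose a constant $t_0\ge R_1/c$ so large that $\chi_{t_0}>0$ on $\ov{B(0,2)}$, and put $\varrho:=\chi_{t_0}*P$. By \eqref{loc} and by \eqref{key} with $R=R_1$,
\begin{equation}\label{rho}
|u|^p\lesssim\varrho,\qquad\int|\xi|^{4-N}|\widehat\varrho\,|^2\,d\xi\lesssim F^2,\qquad\operatorname{supp}\widehat\varrho\subset B(0,1).
\end{equation}

{\bf Step 2: the critical norm.} If $N\ge4$, then \eqref{rho} gives $\|\varrho\|_2\lesssim F$ at once.

For $N=2,3$ we use Hedberg's argument \cite{He}. Put $\sigma:=(4-N)/2>0$, and let $h$ be the Hardy--Littlewood maximal function of $(-\Delta)^{\sigma/2}\varrho$. Then $\|h\|_2\lesssim F$ by \eqref{rho}. For every $t>0$,
\[
\varrho=k_t*\varrho+\sum_{i\ge0}\big(k_{2^{-i-1}t}-k_{2^{-i}t}\big)*\varrho .
\]
The first term is $O(Ft^{1-N})$ by Lemma~\ref{lem:mor}. The $i$-th term of the sum is $O((2^{-i}t)^\sigma h)$, because $|\xi|^{-\sigma}(\widehat k(\xi/2)-\widehat k(\xi))$ belongs to $C_c^\infty$. Hence $\varrho\lesssim Ft^{1-N}+t^\sigma h$. Optimizing in $t$ gives
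\[
\varrho^{\frac{N+2}{N-1}}\lesssim F^{\frac{4-N}{N-1}}h^2,\qquad\text{and so}\qquad\|\varrho\|_{\frac{N+2}{N-1}}\lesssim F .
\]

In all dimensions we have proved $\|u\|_{r_*}\lesssim F^{1/p}$. Since also $\|u\|_\infty\lesssim F^{1/p}$, the same bound holds for all $r\ge r_*$. Scaling back gives \eqref{large}.

For $N\le4$, the exponents in \eqref{large} and \eqref{small} agree at $r=r_*$. Interpolation with $r=p$ gives \eqref{small}.\qed

\section{Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

{\bf Part (i).} Let $v(\rho)$ be the radial solution of $-\Delta_pv=|v|^{p-2}v$ in $\R^N$ with $v(0)=1$. It has an unbounded sequence of zeros \cite{Wa}. For each zero $\mu$, the function $u(x)=v(\mu|x|)$ is an eigenfunction in the unit ball.

Put $P=(p-1)|v'|^p+|v|^p$ and $J=v|v'|^{p-2}v'$. The equation gives
\[
P'=-\frac{p(N-1)}\rho|v'|^p,\qquad(\rho^{N-1}J)'=\rho^{N-1}(p|v'|^p-P).
\]
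So $Y:=\rho^{N-1}P+(N-1)\rho^{N-2}J$ satisfies $Y'=-(N-1)\rho^{N-3}J$. For large $\rho$, the function $Y$ is comparable to $\rho^{N-1}P$, and $|Y'|\lesssim\rho^{-2}Y$. Gronwall's inequality gives $P\lesssim\rho^{1-N}$.

Hence $\|u\|_p\lesssim\mu^{(1-N)/p}$. On the other hand, $\|u\|_r\ge c\mu^{-N/r}$ because $v(0)=1$. This proves (i).

{\bf Part (ii).} These are whispering gallery modes. Let $(\rho,\theta)$ be polar coordinates for $x'$, and let $\mu^p$ be the first eigenvalue of the sector $\Omega_n:=\Omega\cap\{0<\theta<\pi/n\}$. Successive odd reflections extend its eigenfunction to a function $u\in W_0^{1,p}(\Omega)$. This is an eigenfunction in $\Omega$, as one sees by antisymmetrizing test functions over the dihedral group.

Let $(\Lambda,\phi)$ be the first Dirichlet eigenpair of the $p$-Laplacian on $(0,\pi)$, and put $\varepsilon:=n^{-2/3}$. Fix a non-zero $\zeta\in C_c^\infty(\{(t,t''):|t''|<t<1\})$. We test the Rayleigh quotient of $\Omega_n$ with
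\[
\phi(n\theta)\,\zeta\big((1-\rho)/\varepsilon,\ x''/\varepsilon\big).
\]
For $p\ge2$ and $A,B\ge0$ we have $(A+B)^{p/2}\le A^{p/2}+C(A^{p/2-1}B+B^{p/2})$. Therefore
\[
\mu^p\le\Lambda n^p(1+C\varepsilon)+Cn^{p-2}\varepsilon^{-2}+C\varepsilon^{-p}\le\Lambda n^p(1+C\varepsilon).
\]

Poincar\'e's inequality in $\theta$ gives $\mu^p\int|u|^p\ge\Lambda n^p\int\rho^{-p}|u|^p$. It follows that $\mu$ is comparable to $n$, and that
\[
\int(1-\rho)|u|^p\le C\varepsilon\int|u|^p .
\]
Thus half of $\int|u|^p$ is carried by $\Omega\cap\{1-\rho\le2C\varepsilon\}$, a set of measure $O(\varepsilon^{N-1})$. H\"older's inequality proves (ii).\qed

\appendix
\section{A second-order estimate}\label{app:A}

We use the notation of Section~\ref{sec:av}, with $p\ge2$. The solution belongs to $C^{1,\nu}_{\rm loc}(\Om)$ for some $\nu>0$ \cite{DiB}. By Schauder theory it is $C^2$ on the open set $\{w>0\}$.

Let $u^h:=u(\cdot+he_j)$ and $w^h:=|\nabla u^h|$, and let $\zeta$ be Lipschitz with compact support in $\Om$. Test the difference of the equations for $u^h$ and $u$ with $\zeta^2(u^h-u)$. For small $h$ this gives
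\[
\int\zeta^2(w+w^h)^{p-2}|\nabla(u^h-u)|^2\lesssim\int\big(|\nabla\zeta|^2(w+w^h)^{p-2}+\zeta^2(|u|+|u^h|)^{p-2}\big)|u^h-u|^2 .
\]
Hence $w^{(p-2)/2}\nabla u$ and $V$ belong to $W^{1,2}_{\rm loc}(\Om)$. In particular, $f(u)=-\dv V=0$ a.e.\ on $\{w=0\}$, so $P=0$ a.e.\ on that set. Dividing by $h^2$, summing over $j\ge2$ and applying Fatou's lemma, we obtain
\begin{equation}\label{dq}
\int\zeta^2w^{p-2}|\nabla Z|^2\lesssim\int|\nabla\zeta|^2T^\perp+\int\zeta^2P^{1-2/p}|Z|^2 .
\end{equation}

All second derivatives of $u$ except $\partial_1^2u$ are entries of $\nabla Z$. Solving the equation for $\partial_1^2u$ on $\{w>0\}$ gives
\begin{equation}\label{DV}
|\nabla V|\lesssim|u|^{p-1}+w^{p-2}|\nabla Z|.
\end{equation}

It remains to control the last term of \eqref{dq} where $w$ is small. As in the weighted Poincar\'e inequalities of Damascelli and Sciunzi \cite{DS}, we use the equation for this.

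\begin{lemma}\label{lem:second}
For every Lipschitz $\zeta$ with compact support in $\Om$,
\[
\int\zeta^2\mathcal D\lesssim\int(\zeta^2+|\nabla\zeta|^2)\,T^\perp .
\]
\end{lemma}

\begin{proof}
Put $Y:=|Z|^2P^{-2/p}uV$, with $Y=0$ where $P=0$. By homogeneity, $Y$ is a $C^1$ function of $(u,V)$. So $Y\in W^{1,2}_{\rm loc}(\Om)$, and $|Y|\lesssim T^\perp$.

We have $\dv(uV)=pw^p-P$, and \eqref{DV} gives $|\nabla P|\lesssim w(|u|^{p-1}+w^{p-2}|\nabla Z|)$. Since $|u|+w\lesssim P^{1/p}$, the product rule yields
\[
\dv Y=-P^{1-2/p}|Z|^2+O\big(T^\perp+w^{p-2}|Z||\nabla Z|\big)\quad\text{a.e.}
\]
Multiplying by $\zeta^2$ and integrating, we get
\[
\int\zeta^2P^{1-2/p}|Z|^2\lesssim\int(\zeta^2+|\nabla\zeta|^2)T^\perp+\Big(\int\zeta^2T^\perp\Big)^{\frac12}\Big(\int\zeta^2w^{p-2}|\nabla Z|^2\Big)^{\frac12}.
\]
Combine this with \eqref{dq} and Young's inequality.
\end{proof}

\section{Concentration for the $(p,q)$-Laplacian}\label{app:B}

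We prove Proposition~\ref{prop:pq}. Constants may now depend on $q$. After the substitution $u(x)=\mu^{-1}v(\mu x)$, positive solutions of \eqref{pq} correspond to non-trivial critical points of
\[
I(v)=\frac1p\int(|\nabla v|^p-v_+^p)+\frac1q\int(|\nabla v|^q+v_+^q),\qquad v\in W_0^{1,p}(\Om).
\]
For large $\mu$, the first eigenvalue of $-\Delta_p$ in $\Om$ is less than $1$. By \cite[proof of Proposition 2.2, Case (iii)]{BT}, the functional $I$ then satisfies the Palais--Smale condition, and it is bounded below by a positive constant on some set $\{\|v\|_q=\mathrm{const}>0\}$.

Fix $0\le\phi\in C_c^\infty(\R^N)$ with $\|\nabla\phi\|_p<\|\phi\|_p$. For large $\mu$, a translate of $\phi$ is supported in $\Om$, and $I(t\phi)\to-\infty$ as $t\to\infty$. The mountain pass theorem gives a positive solution $v$ with
\[
\Big(\frac1q-\frac1p\Big)\int(|\nabla v|^q+v^q)=I(v)\le\max_{t>0}I(t\phi)=C,
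\]
where $C$ is independent of $\mu$.

Testing the equation with $v$ gives $\int|\nabla v|^p+\int v^q\le\int v^p$. Hence $\|v\|_\infty\ge1$ and $\|\nabla v\|_p\le\|v\|_p$. The Gagliardo--Nirenberg inequality $\|v\|_p\le C\|\nabla v\|_p^\theta\|v\|_q^{1-\theta}$, with $\theta\in(0,1)$, then gives $\|v\|_p\le C\|v\|_q\le C$. Therefore
\[
\frac{\|u\|_\infty}{\|u\|_p}=\mu^{N/p}\frac{\|v\|_\infty}{\|v\|_p}\ge c\mu^{N/p},
\]
as claimed.\qed

\end{document}
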